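# Free factors of Cremona groups of rank at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a field of characteristic zero and let $m\geqslant3$. We prove that the free group on the set $k$ is a free factor of the Cremona group $\operatorname{Bir}_k(\mathbb P^m)$. Its quotients are therefore exactly the groups of cardinality at most $|k|$. Blanc, Schneider and Yasinsky obtained this description of the quotients for $k=\mathbb C$ and $m\geqslant4$. The range $m\geqslant 3$ is optimal. In dimension three, the proof rests on a family of rational, non-$\mathbb Q$-factorial Fano threefolds of degree $1/2$.

## 1. Introduction

### 1.1. Quotients of Cremona groups

The group $\operatorname{Bir}_{\mathbb C}(\mathbb P^m)$ is not simple when $m\geqslant2$ [CL13, BLZ21], and one would like to know its quotients. For $m\geqslant4$, Blanc, Schneider and Yasinsky [BSY, Theorem A] showed that it surjects onto the free group on the set $\mathbb C$. Their proof needs a non-trivial Severi–Brauer surface over $\mathbb C(\mathbb P^{m-2})$, and by Tsen's theorem there is none when $m=3$. We settle this case, allow any ground field of characteristic zero, and replace the quotient by a free factor.

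**Theorem A.** *Let $k$ be a field of characteristic zero and let $m\geqslant3$. There is a group $G_0$ such that*
$$\operatorname{Bir}_k(\mathbb P^m)\simeq G_0*\mathcal F(k),$$
*where $\mathcal F(k)$ is the free group on the set $k$. In particular, $\operatorname{Bir}_{\mathbb C}(\mathbb P^3)$ surjects onto $\mathcal F(\mathbb C)$.*

The bound on $m$ cannot be lowered, because for $m\leqslant2$ the group is generated by involutions [LaS24]. As $|\operatorname{Bir}_k(\mathbb P^m)|=|k|$, the following is immediate.

**Corollary B.** *Under the same assumptions, a group is a quotient of $\operatorname{Bir}_k(\mathbb P^m)$ if and only if its cardinality is at most $|k|$. In particular, $\operatorname{Bir}_k(\mathbb P^m)$ is neither Hopfian nor generated by elements of finite order.*

We do not treat fields of positive characteristic.

### 1.2. Fano threefolds with class group of rank two

A birational model of $\mathbb P^3$ with class group of rank two defines a hyperplane in the space of linear systems: it consists of the systems proportional to the canonical class. If the model is sufficiently rigid, the translates of this hyperplane are disjoint, and the Cremona group acts on the dual tree. We need a rational model for which no automorphism exchanges the two sides.

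**Theorem C.** *Over a field $k$ of characteristic zero, there are $|k|$ geometrically non-isomorphic $k$-rational terminal Fano threefolds $Z$ with the following properties over $\bar k$:*

1. *$(-K_Z)^3=1/2$, $\operatorname{Cl}(Z)\simeq\mathbb Z^2$ and $\operatorname{Aut}(Z)$ is trivial;*
2. *the pair $(Z,\frac1nM)$ is terminal for every mobile linear system $M\subseteq|-nK_Z|$ defining a generically finite map.*

For $m\geqslant4$, determinantal quartic threefolds over $k(\mathbb P^{m-3})$ play the same role.

### 1.3. Relation to other work

Zikas [Zik23] split $\operatorname{Bir}_{\mathbb C}(\mathbb P^3)$ as a free product, using Sarkisov links that occur in no elementary relation; see [LZ20] for surfaces. His links come from sextic double solids, so they are involutions and give factors $\mathbb Z/2\mathbb Z$. We follow his idea, with the Noether–Fano method in place of the Sarkisov program.

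The motivic invariants of Lin and Shinder [LS24, LS25] give free abelian quotients for $m\geqslant4$, and for $m=3$ over certain non-closed fields. They vanish on $\operatorname{Bir}_{\mathbb C}(\mathbb P^3)$. Free quotients of birational groups of sextic del Pezzo surfaces appear in [KY25].

The threefolds of Theorem C have the degree and basket of $X_{6,6}\subset\mathbb P(1,2,2,2,3,3)$. The rigidity of general members of that family [Oka14, AZ16] guided our choice. For constructions from curves on K3 surfaces and from anti-flips, compare [BL12, Tak02]. In Section 5, the use of boundedness and of the covering genus is taken from [BLZ21, BSY].

## 2. Walls

### 2.1. The Noether–Fano method

Put $G=\operatorname{Bir}_k(\mathbb P^m)$. Unless a field is specified, we work over $\bar k$.

A *system* is a linear system on $\mathbb P^m$ without fixed components. The same letter denotes its strict transforms, and their restrictions to generic fibres of fibrations. A system is *big* if it defines a generically finite map. We add systems with non-negative rational coefficients; multiplicities along valuations are additive.

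**Lemma 2.1.1.** *Let $Z\dashrightarrow Z'$ be a birational map of terminal Fano varieties over a field of characteristic zero. Let $M$ be a mobile linear system with $M\sim_{\mathbb Q}-nK_Z$ and $M\sim_{\mathbb Q}-n'K_{Z'}$, where $n,n'>0$. If $(Z,\frac1nM)$ and $(Z',\frac1{n'}M)$ are canonical, then $n=n'$ and the pairs have the same discrepancies. If both are terminal, the map is an isomorphism.*

*Proof.* On a common resolution $U$, write $K_U+\frac1nM\sim_{\mathbb Q}\Theta$ and $K_U+\frac1{n'}M\sim_{\mathbb Q}\Theta'$, with $\Theta,\Theta'$ effective and exceptional over $Z,Z'$ respectively. No multiple of either divisor moves, so $n=n'$ and $\Theta=\Theta'$. In the terminal case, both morphisms contract exactly the components of $\Theta$. The map is then an isomorphism in codimension one, and identifies the anticanonical rings. ∎

**Definition 2.1.2.** A *wall* consists of a subfield $\mathsf K\subset\bar k(\mathbb P^m)$ of transcendence degree $m-3$ over $\bar k$, and a geometrically integral terminal Fano threefold $Z$ over $\mathsf K$ with function field $\bar k(\mathbb P^m)$ and $\operatorname{Cl}(Z)\simeq\mathbb Z^2$, subject to the conditions below.

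Choose a surjection $\lambda_Z\colon\operatorname{Cl}(Z)\to\mathbb Z$ killing $K_Z$, and put $n_Z(M)=M\cdot K_Z^2/(-K_Z)^3$. We say that $M$ *lies on* $Z$ if $\lambda_Z(M)=0$. The conditions are:

- **(W0)** $|\lambda_Z(M)|\leqslant n_Z(M)$ for every system $M$.
- **(W1)** If $M$ is big and lies on $Z$, then $(Z,\frac1nM)$ is terminal, where $n=n_Z(M)$.
- **(W2)** For such $M$, the divisor $K_U+\frac1nM$ has Iitaka dimension $m-3$ on a smooth projective model $U$ of $\mathbb P^m$ where $M$ is free.

For $m=3$, (W2) follows from (W1). The group $G$ acts on the set of walls.

**Lemma 2.1.3.** *A big system lies on at most one wall.*

*Proof.* On the generic fibre, $K_U+\frac1nM$ is equivalent to an effective exceptional divisor. Together with (W2), this shows that $1/n$ is the least $x$ for which $K_U+xM$ is $\mathbb Q$-effective. It also shows that $\mathsf K$ is the function field of the base of the Iitaka fibration of $K_U+\frac1nM$. So $M$ determines $\mathsf K$, and then $Z$ by Lemma 2.1.1. ∎

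### 2.2. An action on a tree

Let $\mathcal H$ be the system of hyperplanes. Let $\Sigma$ be the simplex of finite formal convex combinations of the systems $g\mathcal H$, $g\in G$. Each $\lambda_Z$ is an affine function on $\Sigma$.

**Lemma 2.2.1.** *No vertex of $\Sigma$ lies on a wall, and each finite-dimensional face meets only finitely many walls.*

*Proof.* It suffices to consider a segment $M_t=(1-t)\mathcal H+t\,g\mathcal H$. Let $d=\deg g\mathcal H$.

For small $t\geqslant0$, the pair $(\mathbb P^m,\frac{m+1}{\deg M_t}M_t)$ is terminal. If $M_t$ lay on a wall, the preceding proof would give $m=3$ and $Z\simeq\mathbb P^3$, which is absurd. By symmetry, all crossings lie in some interval $[\varepsilon,1-\varepsilon]$.

At a crossing, (W2) gives $n_Z(M_t)\leqslant d/(m+1)$. By (W0), the integers $\lambda_Z(\mathcal H)$ and $\lambda_Z(g\mathcal H)$ are then bounded. This leaves finitely many values of $t$, and Lemma 2.1.3 concludes. ∎

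The zero sets of distinct walls in $\Sigma$ are disjoint, since otherwise they would share a rational point. Given a $G$-invariant set of walls meeting $\Sigma$, form a graph whose edges are these walls and whose vertices are the complementary regions. It is connected by Lemma 2.2.1, and every edge separates it. So it is a tree $\mathcal T$, on which $G$ acts.

**Proposition 2.2.2.** *Suppose that the edges of $\mathcal T$ have trivial stabilisers and form $|k|$ orbits. Suppose that for each orbit there are a vertex $v$ and $\tau\in G$ such that the path from $v$ to $\tau v$ contains exactly one edge of that orbit. Then $\mathcal F(k)$ is a free factor of $G$.*

*Proof.* By Bass–Serre theory [Ser80], $G$ is the free product of vertex stabilisers and of $\pi_1(G\backslash\mathcal T)$. By assumption, no edge separates $G\backslash\mathcal T$. So, given a spanning tree, every edge lies on a fundamental cycle. These cycles are finite and $k$ is infinite, hence there are $|k|$ of them. ∎

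## 3. A K3 surface of Picard rank eleven

### 3.1. The Picard lattice

In Sections 3 and 4, the indices range over $1\leqslant i\leqslant4$, $5\leqslant j\leqslant9$ and $1\leqslant l\leqslant9$. Let $\Lambda$ consist of the vectors $(a;b_1,\dots,b_9;c)\in\mathbb Z^{11}$ with $b_i\equiv a+c$ and $b_j\equiv a\pmod2$, equipped with the form
$$v^2=\tfrac12\Big(a^2-\sum b_l^2\Big)-6c^2 .$$
Write $\mathbf e_l$ for the standard basis of $\mathbb Z^9$, and use exponents for repeated entries. Put
$$h=(2;0;0),\quad \Gamma_l=(0;-2\mathbf e_l;0),\quad D=(1;(-1)^9;0),\quad B=(3;1^9;0),$$
$$H=(4;1^4,0^5;1),\quad C=(13;2^4,3^5;3),\quad\beta=(8;3^4,2^5;1),\quad A=H+C.$$
Thus $v\cdot h=a$ and $v\cdot\Gamma_l=b_l$. We have
$$h=2D-\sum\Gamma_l,\quad D=2h-B,\quad H=\beta-2h+\sum\Gamma_l,\quad C=D+3H-2\sum\Gamma_j. \tag{1}$$
The lattice $\Lambda$ is even of signature $(1,10)$, with bases $(D,H,\Gamma_l)$ and $(H,C,\Gamma_l)$. Moreover $H^2=C^2=0$ and $H\cdot C=4$.

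**Lemma 3.1.1.** *Let $v=\alpha H+\alpha'C+\sum u_l\Gamma_l\in\Lambda$, $x=v\cdot H$ and $y=v\cdot C$. Then $2v^2=xy-Q(u)$, where $Q(0)=0$, $Q(\pm\mathbf e_j)=4$, and $Q(u)>4$ otherwise.*

*Proof.* Put $p=\sum u_i$ and $q=\sum u_j$. Then $x=4\alpha'+p$, $y=4\alpha+2p+3q$, and
$$Q=4\sum u_l^2+2p^2+3pq=\tfrac34(2p+q)^2+\tfrac1{20}q^2+\epsilon+\tfrac45\epsilon',$$
where $\epsilon=\sum_{i<i'}(u_i-u_{i'})^2$ and $\epsilon'=\sum_{j<j'}(u_j-u_{j'})^2$. Either $\epsilon\geqslant3$, or $\epsilon=0$ and $4\mid p$. Either $\epsilon'\geqslant4$, or $\epsilon'=0$ and $5\mid q$.

Suppose that $Q\leqslant4$. If $\epsilon'\ne0$, then $\epsilon=0$, $|q|\leqslant4$ and $|2p+q|\leqslant1$. So $p=0$ and $u=\pm\mathbf e_j$. If $\epsilon'=0$, then $q\in\{0,\pm5\}$. The case $q=\pm5$ gives $Q\geqslant5$, and $q=0$ gives $Q\geqslant6$ unless $u=0$. ∎

A *root* is a class of square $-2$. By the lemma, every root has $xy\geqslant0$. Equality holds only for $\pm\Gamma_j+\alpha H$, where $x=0$ and $y$ is odd. So no root is orthogonal to $A$.

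Every even lattice of signature $(1,10)$ is the Picard lattice of a complex K3 surface, by [Nik79, Theorem 1.12.4] and the surjectivity of the period map. Applying reflections and a sign, we obtain a K3 surface $S$ with $\operatorname{Pic}(S)=\Lambda$ and $A$ ample.

**Proposition 3.1.2.** *For every such $S$, the following hold.*

1. *The system $|A|$ embeds $S$ in $\mathbb P^5$ as an intersection of three quadrics, and $|H|,|C|$ are elliptic pencils. The $\Gamma_l$ are disjoint twisted cubics, and the $r_j=H-\Gamma_j$ are disjoint lines.*
2. *The system $|h|$ gives a double cover of $\mathbb P^2$ contracting exactly the $\Gamma_l$. Its involution $\iota$ acts by $c\mapsto-c$. All cohomology of $\mathcal O_S(D)$ vanishes.*
3. *The system $|B|$ is an elliptic pencil with irreducible fibres and with section $\beta$. The fixed locus of $\iota$ consists of two fibres $B_1,B_2$.*
4. *The reducible fibres of the elliptic pencil $|h-\Gamma_l|$ have two components, $\Gamma_{l'}$ and $h-\Gamma_l-\Gamma_{l'}$, for $l'\ne l$.*

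*Proof.* (1) An isotropic class with $0<x+y\leqslant3$ would have $Q\leqslant2$, hence $u=0$ and $4\mid x+y$. So there is none. By Saint-Donat [SD74], a primitive ample class of square $8$ with this property embeds $S$ as an intersection of three quadrics.

Effective roots have $x\geqslant0$ and $y>0$. Thus $H$ and $C$ are nef, and the reducible members of $|H|$ are the $\Gamma_j+r_j$, with both summands irreducible. The root $\Gamma_i$ has $(x,y)=(1,2)$. If reducible, it would be the sum of a section of $|H|$ and some $r_j$. But $(\Gamma_i-r_j)^2=-6$.

(2) Suppose that a smooth rational curve other than the $\Gamma_l$ has $a\leqslant0$. Then $b_l\geqslant0$, and intersecting with $H$ gives $3c\leqslant a$. From $\sum b_l^2+12c^2=a^2+4$ we get $\sum b_l^2+3c^2\leqslant4$. The parity conditions force $c=a=0$, so the class is $-\Gamma_l$, which is absurd. Hence $h$ is nef and vanishes only on the $\Gamma_l$.

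Classes with $a=1$ have square at most $-4$. So $|h|$ is free [SD74], and $D$ is not effective. Neither is $-D$, and $\chi(D)=0$. Finally, $S/\iota$ is the blow-up of $\mathbb P^2$ at the nine nodes $p_l$ of the branch sextic. It has Picard rank $10$, which gives the action of $\iota$.

(3) A root with $c=0$ has even coordinates and odd intersection with $B$. A class orthogonal to $B$ has square at most $-6c^2$. So no root is orthogonal to $B$.

The fixed curve of $\iota$ is smooth, of class $3h-\sum\Gamma_l=2B$. A rational component would have all $b_l$ even. Its plane image would then meet no other component of the sextic, and so be the whole sextic. This contradicts $B^2=0$. Hence all components have square zero. Since $\beta^2=-2$ and $\beta\cdot B=1$, the claims follow.

(4) A root with $a=b_l$ satisfies $\sum_{l'\ne l}b_{l'}^2+12c^2=4$. It therefore equals $\pm\Gamma_{l'}$ modulo $h-\Gamma_l$. ∎

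### 3.2. Automorphisms

**Lemma 3.2.1.** *Let $g\in\operatorname{Aut}(S)$. Suppose that $g^*(h-\Gamma_l)=h-\Gamma_9$, and that $g^*$ sends $\{\Gamma_{l'}\}_{l'\ne l}$ onto $\{\Gamma_1,\dots,\Gamma_8\}$. Then the last coordinate $c$ of $g^*\Gamma_l$ is divisible by $4$. If $c=0$, then $g\in\{1,\iota\}$. In particular, only $1$ and $\iota$ preserve $h$.*

*Proof.* Put $f=h-\Gamma_9$ and $\eta=(0;0;1)$. The root $g^*\Gamma_l$ has $b_1=\dots=b_8=0$ and degree $2$ on $f$. Hence $c$ is even and $g^*\Gamma_l=\Gamma_9+c\eta+\frac32c^2f=t(\Gamma_9)$, where $t$ is the isometry
$$t(v)=v+\tfrac c2(v\cdot f)\eta+\big(\tfrac34c^2\,v\cdot f-\tfrac c2\,v\cdot\eta\big)f .$$
Thus $t^{-1}g^*$ fixes $h$ and permutes the nine curves. After composing with $\iota$ if necessary, $g^*=t\rho$, where $\rho$ permutes the coordinates $b_1,\dots,b_9$.

The transcendental lattice has odd rank, so $g$ acts on it by $\pm1$ [Huy16, Corollary 3.3.5]. It acts by the same sign on $\Lambda^\vee/\Lambda$. The class of $\eta/6\in\Lambda^\vee$ is fixed and has order $12$, so the sign is $+1$.

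The vectors $w_i=(1;\mathbf e_i;\frac1{12})$ and $w_j=(1;\mathbf e_j;0)$ lie in $\Lambda^\vee$. Hence $t\rho w_s-w_s\in\Lambda$ for every $s$. The coordinates $b_1,\dots,b_8$ of this difference are those of $\mathbf e_{\rho(s)}-\mathbf e_s$, so the parity conditions give $\rho=1$. Now $tw_1-w_1$ has $b_1=b_5=0$ and last coordinate $c/2$, which must therefore be even. If $c=0$, then $g$ acts trivially on $H^2(S,\mathbb Z)$ and is the identity. ∎

### 3.3. A model over the rational numbers

We use the following specialisation theorem [And96, Théorème 5.2]. In a smooth projective family over a dense open subset of $\mathbb A^N_{\mathbb Q}$, some rational fibre has the same geometric Néron–Severi group as the geometric generic fibre.

**Proposition 3.3.1.** *One can choose $S$ defined over $\mathbb Q$, such that $h,B,\beta,\Gamma_i,\Gamma_9$ and $\sum\Gamma_l$ are represented by divisors defined over $\mathbb Q$, while $B_1,B_2$ are exchanged by $\operatorname{Gal}(\mathbb Q(\sqrt{-1})/\mathbb Q)$.*

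*Proof.* We place a complex surface $S$ as above in a family with a rational base.

*Step 1: data attached to $S$.* The points $p_l$ are the base points of a pencil of irreducible cubics. The surface $S$ is the base change of $S/\iota\to\mathbb P^1_t$ by a double cover $\mathbb P^1_u\to\mathbb P^1_t$. Choose coordinates in which the covering involution and the quotient map are
$$u=(u_0,u_1)\mapsto\bar u=(u_1,-u_0),\qquad t=(t_0:t_1)=(u_0^2-u_1^2:2u_0u_1).$$
For a form $q$, put $\bar q(u)=q(\bar u)$. Then $q\bar q$ is a form in $t$. Write the plane as $\mathbb P(\mathbb C^4/\mathbb C(1,1,1,1))$, with $p_1,\dots,p_4$ the images of the basis vectors.

The section $\beta$ gives a map $\psi\colon\mathbb P^1_u\to\mathbb P^2$ of degree $8$. Let the cubic form $\xi_i$ cut out $\beta\cap\Gamma_i$. Then $\psi_1-\psi_2=\ell_{12}\xi_3\xi_4$, and likewise for the other pairs. Here $\ell=(\ell_{ii'})$ is a nowhere vanishing bivector of quadratic forms, with $\xi\wedge\ell=0$ and $\ell\wedge\ell=0$.

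We have $\beta+\iota\beta=(2h-\sum\Gamma_i)+4B$. So the fibrewise involution defined by the conics through $p_1,\dots,p_4$ exchanges $\beta$ and $\iota\beta$. It also exchanges the two lines of each singular conic. Thus $\bar\ell_{12}$ is proportional to $\ell_{34}$, and similarly for the other two pairs. Rescaling the $\xi_i$, we get
$$\bar\ell_{12}=\ell_{34},\qquad\bar\ell_{13}=\ell_{42},\qquad\bar\ell_{14}=\ell_{23}. \tag{2}$$

*Step 2: the parameter space.* Let $\mathcal P$ be the variety of pairs $(\ell,\xi)$ with $\ell$ nowhere zero, satisfying (2) and $\xi\wedge\ell=\ell\wedge\ell=0$. Write
$$(\ell_{12},\ell_{13},\ell_{14})=(u_0^2+u_1^2)\mathbf a+t_0\mathbf b+t_1\mathbf c .$$
Then $\ell\wedge\ell=0$ reads $\mathbf a^2=\mathbf b^2=\mathbf c^2$, $\mathbf b\cdot\mathbf c=0$. Every component of this variety has dimension at least $6$. The locus $\mathbf b^2=0$ has dimension $5$, and its complement is an image of $\mathbb G_m\times\mathrm{SO}_3\times\mathrm{SO}_3$. So the space of $\ell$ is irreducible and $\mathbb Q$-unirational.

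The bivector $\ell$ defines a subbundle $\mathcal U\subset\mathcal O^4$ of rank $2$ and degree $-2$, and $\xi$ ranges over $H^0(\mathcal U(3))\simeq\mathbb C^6$. Hence $\mathcal P$ is irreducible.

*Step 3: the family.* A point of $\mathcal P$ defines $\psi$ by the formula of Step 1. Equivalently, $\psi=(\xi'_i/\xi_i)_i$ for any $\xi'\in\mathcal U$ independent of $\xi$. By (2), $\mathcal U_{\bar u}=\mathcal U_u^\perp$. So $J=(\xi_i\bar\xi_i)_i$ is a linear form on the plane, cubic in $t$, which vanishes at $\psi(u)$ and $\psi(\bar u)$.

Put $Q_0=(y_1-y_2)(y_3-y_4)$ and $Q_1=(y_1-y_3)(y_4-y_2)$. Then $(Q_0(\psi):Q_1(\psi))=(\phi_0:\phi_1)$, where $\phi_0=\ell_{12}\bar\ell_{12}$ and $\phi_1=\ell_{13}\bar\ell_{13}$. When these forms are coprime, we can write uniquely $J=\phi_0J_0+\phi_1J_1$ with $J_0,J_1$ linear in $t$. We obtain a pencil of cubics $Q_0J_0+Q_1J_1$, whose member over $t(u)$ contains $\psi(u)$.

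For the data of Step 1, the forms $\phi_0,\phi_1$ are coprime, since distinct conics become disjoint on $S$. We then recover the original pencil $Q_0J'_0+Q_1J'_1$. Indeed, $\phi_0J_0'+\phi_1J_1'$ is cubic in $t$ and vanishes at $\psi(u)$ and $\psi(\bar u)$. It is non-zero for every $t$, because the cubics are irreducible. So it is a constant multiple of $J$.

Over an open subset of $\mathcal P$ defined over $\mathbb Q$, we thus get a smooth family of K3 surfaces with section $\beta$, and this family contains $S$. Its geometric generic Picard lattice is therefore $\Lambda$.

*Step 4: making $p_9$ rational.* For general $\ell$, the quadratic forms $q$ with $q\bar q\in\langle\phi_0,\phi_1\rangle$ form a conic with the smooth rational point $\ell_{12}$. Take a general $q$ on the component through this point. Its roots $u',u''$ have distinct images in $\mathbb P^1_t$, and determine the same smooth conic $Q\in\langle Q_0,Q_1\rangle$.

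The formula for $\psi$ identifies both $\mathbb P(\mathcal U_{u'})$ and $\mathbb P(\mathcal U_{u''})$ with $Q$, and $H^1(\mathcal U(1))=0$. So $\psi(u')=\psi(u'')$ defines a quadric of rank four in the space of $\xi$. It is a union of linear spaces, indexed by the common value $p\in Q$. Its vertex $\{\xi(u')=\xi(u'')=0\}$ varies with $q$, so these quadrics sweep out a dense set.

As $Q$ contains $p_1$, the tuples $(\ell,q,p,\xi)$ form a $\mathbb Q$-unirational variety dominating $\mathcal P$. The point $p$ lies on two cubics of the pencil, so it is a base point, and we call it $p_9$.

The specialisation theorem now gives a surface over $\mathbb Q$ with geometric Picard lattice $\Lambda$. The class $A$ is ample on it, because $h$ and the $\Gamma_l$ determine the ample chamber. The fibres $B_1,B_2$ lie over $u_0/u_1=\pm\sqrt{-1}$. ∎

## 4. Rational Fano threefolds of degree 1/2

### 4.1. The construction

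Fix $S$ as in Proposition 3.3.1. By (1), we can fix a smooth curve $C\in|C|$, defined over $\mathbb Q$ and missing the points $\Gamma_i\cap r_j$.

The intersections $V$ of two quadrics containing $S$ are parametrised by $\mathbb P^2$. Take a general one. It is smooth, and $S\in|-K_V|$. The hyperplanes containing $C$ define a fibration $X=\operatorname{Bl}_CV\to\mathbb P^1$, whose fibre class $F$ restricts to $H$ on $S$. We keep the letter $S$ for its strict transforms, which are all isomorphic to $S$ and anticanonical.

The fibre $F_j$ containing $r_j+\Gamma_j$ is a smooth quartic del Pezzo surface. Away from $S$, this is Bertini's theorem. The corresponding hyperplane is tangent to $S$ at finitely many points, and at none of them is it tangent to a general $V$.

Let $X_1\to X$ be the blow-up of the five lines $r_j$, with exceptional divisors $R_j$, and let $E_j$ be the strict transform of $F_j$. We have $N_{r_j/X}=\mathcal O\oplus\mathcal O(-1)$, and $-K_{X_1}|_{R_j}$ embeds $R_j$ as a cubic scroll.

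On $X_1$, we have $S\cdot\Gamma_i=3+1-5=-1$, so $N_{\Gamma_i/X_1}=\mathcal O(-2)\oplus\mathcal O(-1)$. Let $X_2\to X_1$ be the blow-up of the four curves $\Gamma_i$. Write $E_i\simeq\mathbb F_1$ for the exceptional divisors and $\sigma_i$ for their negative sections.

The nine surfaces $E_l\subset X_2$ are disjoint, and $E_l|_S=\Gamma_l$. On $E_l$, the system $|\Gamma_l|$ is a birational morphism to $\mathbb P^2$. It contracts $\sigma_i$ on $E_i$, and five disjoint lines on $E_j$. These $29$ curves miss $S$, so they have normal bundle $\mathcal O(-1)^2$. Let $W$ be obtained by flopping them all, and let $\sigma_i^+$ be the flop of $\sigma_i$. It suffices to regard $W$ as a smooth proper algebraic space.

On $W$, the $E_l$ are disjoint planes with normal bundle $\mathcal O(-2)$. Put $L=2S+\sum E_l$. Using (1), we find
$$S|_S=D-\sum\Gamma_l,\qquad L|_S=h,\qquad L|_{E_l}=0,\qquad L^3=4,\qquad L^2\cdot F=8 .$$
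Restriction $\operatorname{Pic}(W)\to\Lambda$ is an isomorphism, as it sends a basis to $(A,C,r_j,\Gamma_i)$. The base locus of the pencil $|F|$ is $\bigcup\sigma_i^+$, and $L\cdot\sigma_i^+=-F\cdot\sigma_i^+=1$.

**Proposition 4.1.1.** *The system $|L|$ defines a morphism $\varphi\colon W\to\mathbb P^3$, and each $|L-E_l|$ is a free net. Let $\pi\colon W\to Z$ be the Stein factorisation of $\varphi$. Then $Z$ is a terminal Fano threefold of degree $1/2$, with $\operatorname{Cl}(Z)=\mathbb ZK_Z\oplus\mathbb ZF$ and $|-K_Z|=\{\pi(S)\}$. It satisfies* (W0).

*Proof.* Since $(L-S)|_S=D$ has no cohomology, $L-S$ has the same cohomology as $\sum E_l$. Thus $h^0(L-S)=1$ and $h^1(L-S)=0$. So $h^0(L)=4$ and $|L|$ restricts onto $|h|$. Its base locus lies in $\bigcup E_l$ and misses $S$. It is empty, because $L|_{E_l}$ is trivial.

The planes through $\varphi(E_l)$ give the net $|L-E_l|$. It contains $2S+\sum_{l'\ne l}E_{l'}$ and has no base point on this divisor.

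If $\pi$ contracts a divisor, the restriction of that divisor to $S$ is supported on the $\Gamma_l$. Its class is then a combination of the $E_l$, so it is one of them. Hence $K_W=\pi^*K_Z+\frac12\sum E_l$ and $L=\pi^*(-2K_Z)$. This gives the description of $Z$.

If $M|_S=(a;b;c)$, then $n_Z(M)=a$, and we may take $\lambda_Z(M)=c$. The class $H+\frac12\sum\Gamma_i=(4;0;1)$ and its image under $\iota$ are nef. So $3|c|\leqslant a$ for every system $M$. ∎

Near $S$, the morphism $\pi$ is the blow-up of nine points of type $\frac12(1,1,1)$. Note also that $L+F$ is nef.

### 4.2. Null curves

A *null curve* is an irreducible curve contracted by $\pi$ and not contained in any $E_l$. It is disjoint from $S\cup\bigcup E_l$.

**Lemma 4.2.1.** *Let $\gamma$ be a null curve, and put $e=F\cdot\gamma$.*

1. *The curve $\gamma$ is smooth and rational. Its conormal bundle has degree $2$ and no summand of degree less than $-1$. Two distinct null curves meet in a scheme of length at most one.*
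2. *We have $e\geqslant1$.*
3. *If $V$ is general and $e=1$, then $\gamma$ misses every $\sigma_i^+$.*

*Proof.* (1) We have $R^1\pi_*\mathcal O_W=0$, and the fibre containing $\gamma$ has dimension one. So $H^1(\mathcal O_Y)=0$ for every subscheme $Y$ supported on this fibre. Apply this to $\gamma$, to its first infinitesimal neighbourhood, and to a union of two null curves.

(2) Let $\gamma_1\subset X_1$ and $\gamma_2\subset X_2$ be the transforms of $\gamma$. The divisor $F+\sum E_i$ is trivial on the $29$ flopping curves, and $\gamma_2$ misses $S$. Therefore
$$e=F\cdot\gamma_1+\sum E_i\cdot\gamma_2,\qquad\sum E_i\cdot\gamma_2=-K_{X_1}\cdot\gamma_1 .$$
Both summands of $e$ are non-negative. If the first vanishes, then $\gamma_1$ lies in some $R_j$ or in an unmodified fibre, where $-K_{X_1}$ is very ample. So $e\geqslant1$.

(3) Suppose that $e=1$ and that $\gamma$ meets $\sigma_i^+$. Then $\gamma_2$ meets $\sigma_i$. So $\gamma_1$ is a line in some $R_j$ or in an unmodified fibre, and it meets $\Gamma_i$ at a point $o$. We show that each case confines $V$ to a curve in $\mathbb P^2$. Note that a line not contained in $S$ lies on at most one $V$.

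*The curve $\gamma_1$ is a ruling of $R_j$.* Then $\gamma_2$ meets $E_j$ at $o$, necessarily on one of the five flopping lines. That line joins the fixed point $o=\Gamma_i\cap r_j$ to a point of $C$. Such lines form a one-dimensional family.

*The curve $\gamma_1$ is the directrix of $R_j$.* It corresponds to a non-zero section of $N_{r_j/X}\subset N_{r_j/\mathbb P^5}=\mathcal O(1)^4$. This section is tangent to $S$ at the two points $o$ and $C\cap r_j$. Such sections form a two-dimensional vector space. Each non-zero one has non-zero image in $N_{S/\mathbb P^5}|_{r_j}$, and this image determines $V$.

*The curve $\gamma_1$ lies in an unmodified fibre.* If $o\in C$, the corresponding line is tangent to $S$ at a point of $C\cap\Gamma_i$. Such lines form a one-dimensional family.

Assume now that $o\notin C$, and put $\Delta=(C+\sum r_j)|_{\Gamma_i}$, a divisor of degree $7$. The preimage in $N_{\Gamma_i/\mathbb P^5}$ of $N_{S/\mathbb P^5}|_{\Gamma_i}(-\Delta)=\mathcal O(-1)^3$ splits uniquely as $\mathcal O(-2)\oplus\mathcal O(-1)^3$. It contains $N_{\Gamma_i/X_1}$, and its second summand contains the subbundle $\mathcal O(-1)$ defining $\sigma_i$.

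At $o$, this second summand defines a hyperplane $\Pi_o\subset\mathbb P^5$. It is independent of $V$, tangent to $\Gamma_i$ at $o$, and contains our line. It does not contain $C$, because $H\cdot\Gamma_i=1$. So our line joins $o$ to one of the finitely many points of $C\cap\Pi_o$. As $o$ varies, we again get a one-dimensional family. ∎

### 4.3. Rigidity

We use two standard facts about a mobile system $M$ on a smooth threefold, with general members $M_1,M_2$ [Cor00, Corollary 3.4; Puk13, Chapter 2]. Suppose that an exceptional valuation has discrepancy at most zero for $\frac1nM$. If its centre is a curve $\gamma$, then $\operatorname{mult}_\gamma M\geqslant n$. If its centre is a point $q$, then $\operatorname{mult}_q(M_1\cdot M_2)\geqslant4n^2$. These follow from the usual strict versions by slightly decreasing $n$.

**Proposition 4.3.1.** *For general $V$, the threefold $Z$ satisfies* (W1).

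*Proof.* On $W$, write $M\equiv\frac n2L-\sum\mu_lE_l$. Since $M$ is big,
$$0<M\cdot(L-E_l)^2=2n-4\mu_l .$$
So the $E_l$ have positive discrepancy, and it suffices to prove that $(W,\frac1nM)$ is terminal. This holds near $E_l$, because $M|_{E_l}$ has degree $2\mu_l<n$.

The cycle $\Xi=M_1\cdot M_2$ satisfies
$$\Xi\cdot L=n^2,\qquad\Xi\cdot F=2n^2-2\sum\mu_i^2\leqslant2n^2 .$$
As $M$ is big, $\Xi$ has a moving component on which both $L$ and $F$ are positive. This accounts for the strict inequalities below.

Let $q\notin\bigcup E_l$, and let $\gamma$ be a curve through $q$. If $\gamma$ is not null, then $\operatorname{mult}_q\gamma\leqslant L\cdot\gamma$. If it is null, then $\operatorname{mult}_q\gamma=1\leqslant F\cdot\gamma$. Since $L$ and $L+F$ are nef,
$$\operatorname{mult}_q\Xi<\Xi\cdot(2L+F)\leqslant4n^2 .$$
This excludes points. A curve with $L\cdot\gamma>0$ has $\operatorname{mult}_\gamma M<n$, because $\Xi\cdot L=n^2$.

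Finally, let $\gamma$ be null, with $\mu=\operatorname{mult}_\gamma M$ and $e=F\cdot\gamma$. Blow it up, with exceptional divisor $E$, and put $s=\min(e,2)$. We check with Lemma 4.2.1 that $N=sL+F-E$ is nef.

- On $E$, it is the tautological class of the nef bundle $N_{\gamma/W}^\vee(e)$.
- On another null curve, $F$ has degree at least one and $E$ has degree at most one.
- The planes $E_l$ miss $\gamma$, so $N$ is nef on them.
- On every remaining curve, $L-E$ is non-negative, as one sees from a general plane through $\varphi(\gamma)$. So is $(s-1)L+F$, unless $s=1$ and the curve is some $\sigma_i^+$. In that case the curve misses $\gamma$, and $N$ has degree zero on it.

Since $E^3=2$ and $M\cdot\gamma=0$, we obtain
$$0<(M-\mu E)^2\cdot N\leqslant(s+2)n^2-(e+2)\mu^2 .$$
Hence $\mu<n$. ∎

### 4.4. Proof of Theorem C

Choose a subfield $k_0\subseteq k$, purely transcendental over $\mathbb Q$, over which $k$ is algebraic. Then $|k_0|=|k|$ and $\sqrt{-1}\notin k_0$. Take $V$ general and defined over $k_0$. Then $Z=Z_V$ is defined over $k_0$, and projection from $r_9$ makes it $k_0$-rational.

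An isomorphism $Z_V\to Z_{V'}$ respects the unique anticanonical divisors. It lifts to a map $W\dashrightarrow W'$ which is an isomorphism in codimension one and near $S$. By Lemma 3.2.1, it induces $1$ or $\iota$ on $S$.

If it induces $1$, it respects the identifications of the Picard groups with $\Lambda$, hence the pull-backs of the hyperplane class. It is then given by an automorphism of $\mathbb P^5$ fixing $S$ pointwise. So $V=V'$ and the map is the identity. Consequently, each isomorphism class arises from at most two $V$, and there are $|k|$ classes.

It also follows that a non-trivial automorphism $g$ of $Z$ would be unique, of order two, and equal to $\iota$ on $S$. By uniqueness it is defined over $k_0$. It acts on $N_{S/W}$ by a sign along each of $B_1$ and $B_2$. The two signs are equal, because these curves are conjugate over $k_0$.

However, $N_{S/W}$ has degree one on $\Gamma_1$, and the two fixed points of $\iota$ on $\Gamma_1$ lie on $B_1$ and $B_2$. So the signs are opposite. This contradiction shows that $\operatorname{Aut}(Z)$ is trivial. Propositions 4.1.1 and 4.3.1 give the other assertions. ∎

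### 4.5. Translations and the proof of Theorem A for $m=3$

Let $T_l\to Z$ be the blow-up of the point $\pi(E_l)$, and let $\bar S\subset T_l$ be the image of $S$. The net $|L-E_l|$ defines a morphism $f_l\colon T_l\to\mathbb P^2$, and $2\bar S\sim-2K_{T_l}$ is the pull-back of a line. By Proposition 3.1.2(4), the fibres over this line are irreducible curves.

**Lemma 4.5.1.** *A birational map $T_9\dashrightarrow T_l$ which respects the nets and their members $2\bar S$ is an isomorphism in codimension one, and an isomorphism near $\bar S$.*

*Proof.* Both threefolds are terminal, with canonical class trivial over $\mathbb P^2$. This gives the first claim. Near $\bar S$ they are $\mathbb Q$-factorial and flat over $\mathbb P^2$. The strict transform of an ample divisor is positive on a general fibre, hence on the irreducible fibres over the line. It is therefore relatively ample near these fibres, which gives the second claim. ∎

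Put $T=T_9$ and $\mathcal R=|L-E_9|$. The class $S|_S=(1;1^9;0)$ is not an integral combination of components of members of $|h-\Gamma_9|$. So it is non-trivial on a general member. The corresponding double fibre of $f_9$ thus has $h^0(\mathcal O)=1$. It follows that the generic fibre of $f_9$ is a geometrically connected curve of genus one.

Write $\deg$ for the degree on this curve. We have $\deg E_9=4$ and $\deg F=8$. Let $\tau$ be the translation by the degree zero divisor $F-2E_9$. It is defined over $k$, so $\tau\in G$.

The group $\operatorname{Cl}(T)$ has basis $\bar S,E_9,F$. A vertical prime divisor other than $\bar S$ meets $\bar S$ in fibres, so its class is a multiple of $\bar S$. Hence $E_9$ and $F$ are independent on the generic fibre. There, $\tau$ sends a class $M$ to $M+(\deg M)(F-2E_9)$. By Lemma 4.5.1, every system satisfies
$$\lambda_Z(\tau M)=\lambda_Z(M)+\deg M,\qquad\text{so}\qquad\lambda_{\tau Z}=\lambda_Z-\deg. \tag{3}$$
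Big systems have positive degree. So $\lambda_Z$ takes both signs on the systems $\tau^s\mathcal H$, $s\in\mathbb Z$, and the wall $Z$ meets $\Sigma$.

*Proof of Theorem A for $m=3$.* Let $\mathcal T$ be the tree of all translates of the walls $Z_V$. By §4.4, its edges have trivial stabilisers and form $|k|$ orbits.

Let $v$ be the end of the edge $Z$ on which $\lambda_Z>0$. By (3), the path from $v$ to $\tau v$ consists of the edges strictly between $Z$ and $\tau Z$, followed by $\tau Z$. By Proposition 2.2.2, it suffices to show that no translate $Z'$ of $Z$ lies strictly between them.

Suppose that one does, and take a rational point $M\in\Sigma$ on $Z$. Then $\lambda_{Z'}$ has opposite signs at $M$ and $\tau M$. The rays $M+s\mathcal R$ and $\tau M+s\mathcal R$, $s\geqslant0$, lie on $Z$ and $\tau Z$ respectively. By Lemma 2.1.3, $\lambda_{Z'}$ vanishes on neither. Hence $\lambda_{Z'}(\mathcal R)=0$.

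Apply (W1) to $s\mathcal R$ plus a very ample pluri-anticanonical system, and let $s\to\infty$. This shows that $\mathcal R$ gives canonical pairs on both $Z$ and $Z'$. By Lemma 2.1.1, $\mathcal R\subset|-2K_{Z'}|$, and every divisor on $Z'$ has discrepancy zero for $(Z,\frac12\mathcal R)$. Every divisor on $Z'$ is therefore a divisor on $T$.

The surface $S$ is not ruled, so it is not contracted on $Z'$. As $2\bar S\in\mathcal R$, it is the anticanonical divisor of $Z'$. On $Z'$, the net $\mathcal R$ is thus given by the planes through a point of the image of $S$ in $\mathbb P^3$. This point is a node of the branch sextic, because the induced pencil on $S$ has genus one rather than two.

Identifying $Z'$ with $Z$, we obtain a map $T\dashrightarrow T_l$ as in Lemma 4.5.1. It induces an automorphism of $S$ as in Lemma 3.2.1. So the transform $E'\subset T$ of $E_l$ has $\deg E'=4$ and $c=\lambda_Z(E')\in4\mathbb Z$.

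On $\operatorname{Cl}(T)$, the form $\lambda_{Z'}$ kills $K_T$ and $E'$, so it is proportional to $\lambda_Z-\frac c4\deg$. Its signs at $M$ and $\tau M$ now force $0<c<4$, a contradiction. ∎

## 5. Fibrations in determinantal quartics

### 5.1. The generic fibre

Let $m\geqslant4$ and $\delta=m-3$. A linear projection $\mathbb P^m\dashrightarrow\mathbb P^\delta$, given by a system $\mathcal A$, has generic fibre $\mathbb P^3$ over $\mathsf K=\bar k(\mathbb P^\delta)$.

We recall the classical determinantal construction; it is the case $(g,d)=(11,10)$ of [BL12]. For a general $4\times4$ matrix $N$ of linear forms on $\mathbb P^4$, the quartic $Z_N=\{\det N=0\}$ has twenty nodes. They are cut out by cubics and span $\mathbb P^4$.

The kernels of $N$ and of its transpose give two small resolutions. Each is the blow-up of $\mathbb P^3$ along a smooth curve. Let $H^\pm$ be the two systems of planes, let $E^\pm$ be the exceptional divisors, and put $P=-K_{Z_N}$. On the blow-up of the nodes, with exceptional divisors $E_q$, both $H^\pm$ are free, and
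$$P=4H^\pm-E^\pm,\qquad H^++H^-=3P-\sum E_q. \tag{4}$$

We have $\operatorname{Cl}(Z_N)=\mathbb ZP\oplus\mathbb ZH^+$, and $H^\pm$ span the mobile cone. As $\lambda(H^\pm)=\pm1$ and $n(H^\pm)=3/2$, condition (W0) holds.

The matrix is recovered from the kernel of $H^0(P)\otimes H^0(H^+)\to H^0(P+H^+)$. So $Z_N$ determines $N\in\mathbb A^{80}$ up to transposition and the action of $\mathrm{GL}_4^2\times\mathrm{GL}_5$, a group of dimension $57$.

Choose a general line $N_0+xN_1$ over $k$. By the dimension count, a general point of the line is determined by the isomorphism class of its quartic. The variety of matrices with two distinct marked points of rank at most $2$ is irreducible. So, by Bertini's theorem, the monodromy along the line is $2$-transitive on the nodes.

Let $\alpha$ be the ratio of two general forms of degree $d\gg0$ on $\mathbb P^\delta_k$, and put $Z=Z_{N_0+\alpha N_1}$.

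For a fixed connected cover $Y\to\mathbb P^1$, the pull-back by a general $\alpha$ is a smooth ample divisor in $\mathbb P^\delta\times Y$, hence irreducible. Therefore $\operatorname{Gal}(\bar{\mathsf K}/\mathsf K)$ is $2$-transitive on the nodes of $Z$.

Let $\Omega$ be this pull-back when $Y$ is the curve of nodes. By adjunction, $K_\Omega-(d-\delta-1)\mathcal A$ is nef. Hence, if $\Omega$ is covered by curves of geometric genus $g$, then
$$2g-2\geqslant d-\delta-1. \tag{5}$$

### 5.2. The wall conditions

**Lemma 5.2.1.** *The quartic $Z$ satisfies* (W1).

*Proof.* Let $M\subseteq|nP|$ be big and defined over $\mathsf K$. We use the facts recalled in §4.3, over $\bar{\mathsf K}$. The cycle $M_1\cdot M_2$ has degree $4n^2$, and has a moving component which is not a line. This excludes smooth points.

Suppose that a node $q$ is the centre of a valuation of non-positive discrepancy. Then $\nu=\operatorname{ord}_{E_q}M\geqslant n$ by [Cor00, Theorem 3.10]. The same holds at all twenty conjugate nodes. Intersecting $M^2$ with the nef class in (4) gives $12n^2-40\nu^2\geqslant0$, which is false.

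The union of the curves of multiplicity at least $n$ is defined over $\mathsf K$ and has degree at most $3$. It contains at most nine nodes, hence none. Let $\gamma$ be a component; we apply Pukhlikov's cone argument [Puk13].

A cone over $\gamma$ with general vertex cuts out a residual curve $R$ of degree $3\deg\gamma$. This curve meets $\gamma$ at the $3\deg\gamma$ distinct points cut out by the polar cubic of the vertex. It passes through a general point of $Z$ and has no component in the base locus of $M$. Since $M$ is big, $n\deg R>\operatorname{mult}_\gamma M\cdot\deg R$, a contradiction. ∎

**Lemma 5.2.2.** *If $d$ is large in terms of $m$, then $Z$ satisfies* (W2).

*Proof.* Let $\mathcal Z\to\mathbb P^\delta$ be a normal projective model of $Z$, and let $U\to\mathcal Z$ be a resolution on which $M$ is free. The divisor $K_U+\frac1nM+s\mathcal A$ is effective for large $s$. Take the least $s\geqslant0$ for which it is pseudo-effective. Choose a general big boundary $\Delta\sim_{\mathbb R}\frac1nM+s\mathcal A$ such that $(U,\Delta)$ is $\frac12$-lc.

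For klt pairs with big boundary, we use non-vanishing, the existence and finiteness of ample models, and the base point free theorem [BCHM10]. Let $U_1$ be the ample model of $K_U+\Delta$ over $\mathcal Z$. By (W1), its generic fibre is $Z$. So $K_{U_1}+\Delta_1$ is equivalent to an effective vertical divisor.

Fix an ample divisor $A_1$ on $U_1$. The ample model $U'$ of $K_{U_1}+\Delta_1+\varepsilon A_1$ does not depend on $\varepsilon$, for small $\varepsilon>0$. The map $U_1\dashrightarrow U'$ is an isomorphism outside that vertical divisor. Thus $U'$ contains the part of $\mathcal Z$ over a dense open subset of $\mathbb P^\delta$.

The pair $(U',\Delta')$ is $\frac12$-lc, and $K_{U'}+\Delta'$ is nef, hence semiample. The associated contraction $U'\to B'$ contracts the quartic fibres.

If $\dim B'=\delta$, then $K_U+\Delta-\varepsilon\mathcal A$ is pseudo-effective for small $\varepsilon>0$. So $s=0$, and (W2) holds.

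Suppose that $\dim B'<\delta$. A general fibre $\Phi$ of $U'\to B'$ is $\frac12$-lc with respect to a big boundary equivalent to $-K_\Phi$. Such varieties of dimension at most $m$ form a bounded family [Bir21, Corollary 1.2]. So the positive-dimensional components of $\operatorname{Sing}\Phi$ are covered by curves whose genus is bounded in terms of $m$.

The nodes of the quartics in $\Phi$ sweep out components of $\operatorname{Sing}\Phi$ of dimension $\delta-\dim B'>0$. Hence $\Omega$ is covered by curves of bounded genus. This contradicts (5) for large $d$. ∎

### 5.3. Proof of Theorem A for $m\geqslant4$

We check the hypotheses of Proposition 2.2.2.

*Stabilisers.* An element fixing the wall $Z$ induces some $\sigma\in\operatorname{Bir}(\mathbb P^\delta)$. By the choice of the line, $\alpha\circ\sigma=\alpha$. This forces $\sigma=1$. Indeed, for $\delta=1$ a general rational function of large degree has no deck transformation. For $\delta\geqslant2$, a general hypersurface of large degree has no non-trivial birational self-map [MM64].

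So the element lies in $\operatorname{Aut}_{\mathsf K}(Z)\subset\mathrm{PGL}_5(\mathsf K)$. It commutes with a $2$-transitive action on the nodes, and therefore fixes each node. Its eigenspaces divide the nodes into at most five blocks, permuted by the Galois group. There is thus one block, and the element is trivial.

*Orbits.* If two lines give walls in the same orbit, then the second lies in the closure of the translates of the first under transposition and $\mathrm{GL}_4^2\times\mathrm{GL}_5$. This is a proper closed subset of $\mathbb A^{80}$. Fewer than $|k|$ proper closed subsets cannot cover the $k$-points of an affine space. So we obtain $|k|$ orbits.

*Paths.* Let $\tau\in\operatorname{Bir}_{k(\mathbb P^\delta)}(\mathbb P^3)\subset G$ be the determinantal transformation, so that $\mathcal H$ and $\tau\mathcal H$ restrict to $H^+$ and $H^-$. The wall $Z$ meets the segment $M_t=(1-t)\mathcal H+t\,\tau\mathcal H$ at $t=1/2$. We show that no other wall $(\mathsf K',Z')$ meets it.

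Suppose first that $\mathsf K'=\mathsf K$. By Lemma 2.1.3 and symmetry, we may assume that the crossing has $t<1/2$. By (4), on the generic fibre
$$M_t=(1+10t)H^+-3tE^+-t\sum E_q .$$
So $(\mathbb P^3_{\mathsf K},\frac4{1+10t}M_t)$ is terminal. Lemma 2.1.1 gives $Z'\simeq\mathbb P^3_{\mathsf K}$, which is absurd.

Suppose now that $\mathsf K'\ne\mathsf K$. The systems $\mathcal H+s\mathcal A$, $s\geqslant0$, are free on the blow-up of the centre of the projection. There, every divisor of Iitaka dimension $\delta$ is a multiple of $\mathcal A$. By (W2), none of these systems lies on $Z'$. The same holds for the systems $\tau\mathcal H+s\mathcal A$.

Since $\lambda_{Z'}$ has opposite signs on these two rays, $\lambda_{Z'}(\mathcal A)=0$. So, for the crossing parameter $t$, all the systems $M_t+s\mathcal A$ lie on $Z'$. Also $n_{Z'}(\mathcal A)>0$, because $\mathsf K\not\subseteq\mathsf K'$. Hence $n=n_{Z'}(M_t+s\mathcal A)$ tends to infinity with $s$. For large $s$, the divisor $K_U+\frac1n(M_t+s\mathcal A)$ is then negative on a general line in a general fibre of the projection. This contradicts (W2).

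Proposition 2.2.2 now completes the proof. ∎
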